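# Finite-time blow-up for defocusing quasilinear and semilinear Schrödinger equations in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that smooth solutions of defocusing quasilinear Schrödinger equations on $\mathbb T^3$ can develop singularities while $|u|$ stays bounded above and below. The same holds for the Euler–Korteweg system with any pressure, for an open dense set of capillarities. The method also shows that the three-dimensional defocusing NLS blows up for every sufficiently large odd power. The proofs use no computer assistance.

## 1. Introduction

We consider
$$iu_t+\Delta u+h'(|u|^2)\,\Delta[h(|u|^2)]\,u=g(|u|^2)u. \tag{1.1}$$
For $g\ge0$ the conserved energy is a sum of nonnegative terms. Writing $u=\sqrt\rho\,e^{i\phi/2}$ gives the Euler–Korteweg system
$$\rho_t+\operatorname{div}(\rho\nabla\phi)=0,\qquad \phi_t+\tfrac12|\nabla\phi|^2+2g(\rho)=K(\rho)\Delta\rho+\tfrac12K'(\rho)|\nabla\rho|^2 \tag{1.2}$$
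with $K=1/\rho+2h'^2$.

**Previous results.** Iandoli [1] proved local well-posedness of (1.1) in $H^s(\mathbb T^d)$ for $s>d/2+2$. Berti, Maspero and Murgante [2] did the same for (1.2). The question left open is whether defocusing solutions are global. For $g(\rho)=\rho$ there are long-time existence results for small data [3]. Cacchiò, Giuliani, Iandoli and Scandone [4] obtained arbitrarily large, but finite, norm growth on $\mathbb T^2$. For nonconstant $h$, the blow-up results I know are virial arguments that need a focusing term, as in [5].

In the semilinear case $h=0$, $g=\rho^p$, Merle, Raphaël, Rodnianski and Szeftel [6] proved blow-up for $(d,2p+1)=(5,9),(6,5),(8,3),(9,3)$; see [7] for tori. Buck, Carballeira, Gómez-Serrano and Shi [8] added $(3,27),(4,9),(5,7)$ by a computer-assisted construction of self-similar profiles. A preprint of OpenAI, described in [9], gives stable blow-up on $\mathbb T^{12}$ for arbitrarily large odd powers. To my knowledge, $27$ is the only power known in dimension three.

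**New results.** Give $C^\infty(0,\infty)$ the topology of locally uniform convergence of all derivatives.

**Theorem A.** *There is an open dense set $\mathcal K$ of positive functions in $C^\infty(0,\infty)$ with the following property. For every $K\in\mathcal K$, every smooth $g$ and every $d\ge3$, system (1.2) has a smooth solution on some $[0,T)\times\mathbb T^d$, $T<\infty$, with*
$$0<c\le\rho\le C,\qquad \|\nabla\rho(t)\|_{L^\infty}\asymp(T-t)^{-1/2}.$$
*For all sufficiently large $q$, the set $\mathcal K$ contains the capillarity given by $h(\rho)=\rho^q$. In particular, for all large integers $q$,*
$$iu_t+\Delta u+q|u|^{2q-2}\Delta(|u|^{2q})\,u=|u|^2u$$
*has smooth solutions on $\mathbb T^3$ that stay bounded while their gradient blows up.*

Without the quasilinear term, the last equation is globally well-posed.

**Theorem B.** *For every sufficiently large integer $p$, the equation $iu_t+\Delta u=|u|^{2p}u$ has a solution in $C([0,T);H^\infty)$, $T<\infty$, with $\|u(t)\|_{L^\infty}\asymp(T-t)^{-1/(2p)}$. This holds on $\mathbb R^3$ and on every $\mathbb T^d$, $d\ge3$.*

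Three is the lowest dimension in which these problems are energy-supercritical. The thresholds for $p$ and $q$ are not explicit, and I make no claim about stability or small data.

**The mechanism.** A self-similar profile that is smooth at the origin generally has an oscillating tail, which corresponds to rough data. We cancel this tail. A steep nonlinearity is negligible in a large core and acts only on a distant shell, where it generates a second oscillating wave. One parameter tunes the modulus of that wave, and another turns its phase relative to the first. We never compute its amplitude. We only show that it is not always negligible (Lemmas 3.1 and 4.1).

Sections 2–4 construct the profiles. Section 5 turns them into the solutions of Theorems A and B.

## 2. The profile equation

Let $\tau=T-t$, $x\in\mathbb R^3$ and $y=|x|/\sqrt{2\Lambda\tau}$. We look for solutions
$$\rho=\bar\rho\,\tau^{-\alpha\eta}e^{\eta r(y)},\qquad \phi=\eta\Lambda\big(\Phi(y)-\tfrac12\log\tau\big), \tag{2.1}$$
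and define $a(r)>0$ by $\rho K(\rho)=\Lambda^2a(r)^2$. There are two cases, each with a free parameter $\varepsilon>0$.

* **Case A.** Here $\alpha=0$, $g=0$ and $K=K_0+(\rho/\rho_*)^n$, with $K_0>0$ fixed. Take $\eta=2/(n+1)$ and $\Lambda^2=\rho_*K_0(\rho_*)/\varepsilon^2=\rho_*(\bar\rho/\rho_*)^{n+1}$. As $n\to\infty$, we have $a^2\to\varepsilon^2+e^{2r}$ in $C^\infty_{\rm loc}$, locally uniformly in $\varepsilon$ and $\rho_*$.
* **Case B.** Here $\alpha=1$, $g=\rho^p$ and $K=1/\rho$. Take $\eta=1/p$, $a=\varepsilon=1/\Lambda$ and $\bar\rho^{\,p}=\eta/(4\varepsilon)$.

In both cases (1.2) becomes
$$\begin{aligned}&2\alpha+yr'+y^{-2}(y^2\Phi')'+\eta r'\Phi'=0,\\ &1+y\Phi'+\tfrac\eta2\Phi'^2+\alpha e^r=ay^{-2}(y^2ar')'+\tfrac\eta2a^2r'^2.\end{aligned} \tag{2.2}$$
The state variables are $r$ and $w=P+iQ$, where $P=y(1+y\Phi')$ and $Q=y^2ar'$. At $\eta=0$,
$$w'=\frac{iy}{a}(w+\alpha ye^r)+1-2\alpha y^2,\qquad r'=\frac{Q}{y^2a}. \tag{2.3}$$

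### 2.1. The two ends

A solution of (2.2) is *central* if it is smooth and radial near $0\in\mathbb R^3$. Integrating each equation once from $0$ gives a contraction in $C^1$, and elliptic regularity gives smoothness. So there is one central solution for each $r(0)$, depending continuously on all the data.

At infinity put $z=y^{-2}$, $r=R-2\alpha\log y$, $y\Phi'=-1+zV$ and $U=-2R_z$. Then (2.2) reads
$$\begin{aligned}2z^2V_z&=U-1+2\alpha\eta+z(\cdots),\\ 2a^2z^2U_z&=-V-\tfrac\eta2-\alpha e^R-2\alpha a^2(1-\eta)+z(\cdots),\end{aligned}$$
where the dots are smooth functions of $(z,R,U,V)$. A solution is *outer* if $(R,U,V)$ is smooth up to $z=0$. By the following classical lemma, there is one outer solution for each $b=R(0)$.

**Lemma 2.1.** *Consider a smooth system*
$$x_z=\mathsf f(z,x,v),\qquad z^2v_z=\mathsf B(x)v+\mathsf b(x)+z\,\mathsf g(z,x,v),$$
*where $\mathsf B(x(0))$ has distinct nonzero imaginary eigenvalues. For given $x(0)$ there is a unique solution smooth on some $[0,z_0]$. It depends continuously on the data, and holomorphically on holomorphic parameters of a linear system with fixed $\mathsf B$.*

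*Proof.* The Taylor coefficients are determined recursively. Subtract the Taylor polynomial of degree $k+1$. The remainder solves $z^2e_z=Me+\mathcal R(z,e)$, where $e^{tM}$ is bounded on $\mathbb R$ and $\mathcal R(z,0)=O(z^{k+2})$. For small $z$ we have $|\partial_e\mathcal R|\le C(z+|e|)$, with $C$ independent of $k$. For large $k$ and small $z_0$,
$$e\mapsto\int_0^ze^{(1/s-1/z)M}\mathcal R(s,e(s))\,s^{-2}ds$$
is a contraction on $\{|e|\le z^k\}$, with constant $O(1/k)$. By uniqueness, all large $k$ give the same solution. The equation then gives expansions of all its derivatives. The contraction is locally uniform in the data. ∎

**Proposition 2.2.** *In each case there is a compact interval $I\subset(0,\infty)$ with the following property. Let $\eta$ be small. In case A, let the continuous family $a(\cdot\,;\varepsilon)$ be sufficiently close to $(\varepsilon^2+e^{2r})^{1/2}$ in $C^\infty_{\rm loc}$, uniformly for $\varepsilon\in I$. Then, for some $\varepsilon\in I$, system (2.2) has a solution that is both central and outer.*

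We use the Poincaré–Miranda theorem in the following form.

**(PM)** *Let $f_3$ be continuous on a box in $\mathbb R^3$, and let $f_1,f_2$ be continuous on a relatively open neighbourhood $\mathcal U$ of $\{f_3=0\}$. Suppose each $f_j$, where defined, has strict opposite signs on the $j$-th pair of faces. Then the $f_j$ have a common zero. So do all perturbations that are small enough on compact subsets of $\mathcal U$.*

To reduce this to the usual statement, take a cutoff supported in $\mathcal U$ and equal to $1$ on some set $\{|f_3|\le c\}$. Use it to interpolate $f_1,f_2$ with affine functions of the right signs, and to cut off the perturbation.

By continuous dependence, it suffices to set up (PM) for the limit system (2.3). Below, $c,C$ are absolute constants and $\delta=e^{-L}$. The number $L$ is taken large after all other parameters have been fixed.

### 2.2. The core

Let $\mathsf w(s)=\int_0^se^{i(s^2-t^2)/2}dt$ and $\mathcal G(s)=\int_s^\infty t^{-2}\operatorname{Im}\mathsf w(t)\,dt$. The next lemma is equivalent to the absence of the Gibbs phenomenon for Cesàro means of order $1/2$ [10].

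**Lemma 2.3.** *We have $\mathcal G>0$ on $[0,\infty)$, and $\mathcal G(s)=\frac1{2s^2}+O(s^{-3})$ at infinity.*

*Proof.* We have $t^{-1}\operatorname{Im}\mathsf w(t)=\int_0^1\sin(t^2(1-v^2)/2)\,dv$. Put $\lambda=s^2/2$. Then
$$2\mathcal G=\int_0^\infty\sin(\lambda t)\frac{1-\sqrt{(1-t)_+}}{t}\,dt=\int_0^\infty e^{-\lambda v}\Big(\frac1{2\operatorname{Re}\sqrt{1-iv}}+\operatorname{Re}\frac{e^{i\lambda}\sqrt{-iv}}{1+iv}\Big)dv,$$
by moving the contours to the vertical rays from $0$ and $1$. This gives the expansion. It also gives
$$2\mathcal G\ge\int_0^\infty e^{-\lambda v}\frac{\frac12-\sqrt v}{\sqrt{1+v^2}}\,dv\ge\frac4{\sqrt{17}}\Big(\frac1{2\lambda}-\frac{\sqrt\pi}{2\lambda^{3/2}}\Big),$$
where the second inequality is strict. So $\mathcal G>0$ for $\lambda\ge\pi$. For $\lambda\le\pi$ the function $\mathcal G$ is decreasing. ∎

**Lemma 2.4.** *Let $\delta\le\varepsilon\le\delta L^2$, $|\gamma|\le L$ and $y_0=1/L$. In both cases (2.3) has a central solution, continuous in $(\varepsilon,\gamma)$, with*
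$$r(y_0)=\gamma-\tfrac12L^2+O(\varepsilon),\qquad w(y_0)=\sqrt{\pi\varepsilon/2}\;e^{i(y_0^2/2\varepsilon-\pi/4)}+O(\varepsilon L).$$

*Proof.* If $a$ is replaced by $\varepsilon$ and $e^r$ is dropped, the central solution is
$$w^0=(1+2i\alpha\varepsilon)\sqrt\varepsilon\,\mathsf w(y/\sqrt\varepsilon)-2i\alpha\varepsilon y.$$
It has the stated value at $y_0$. Normalize $r^0(y_0)=\gamma-L^2/2$. Integration and Lemma 2.3 give
$$r^0=-\varepsilon^{-1}\mathcal G(y/\sqrt\varepsilon)+O(L)\le-cL^2\quad\text{on }[0,y_0].$$
Take the true solution with $r(0)=r^0(0)$. While $|r-r^0|\le1$, we have $|w-w^0|'\le y^2e^{-cL^2}$. Since $|\operatorname{Im}w^0|\le Cy^3/\varepsilon$, it follows that $|r-r^0|\le e^{-cL^2}$, after decreasing $c$. This closes the bootstrap. ∎

## 3. Proof of Proposition 2.2 in case A

Here $a=(\varepsilon^2+e^{2r})^{1/2}$, and we also allow $\varepsilon=0$. Put
$$\sigma=a/y,\qquad \mu=\sigma(y^{-1}+y^{-3}),\qquad\kappa=a_r/a\in(0,1],\qquad\zeta=w/\sigma-i.$$
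Then $w'=1+iw/\sigma$, and
$$\zeta'=\frac{i\zeta}\sigma+(\zeta+i)\Big(\frac1y-\kappa r'\Big),\qquad r'=\frac{1+\operatorname{Im}\zeta}{y^3}, \tag{3.1}$$
$$\Big(r+\frac P{y^3}+\frac1{2y^2}\Big)'=-\frac{3P}{y^4}. \tag{3.2}$$
Since $\big||w|'\big|\le1$, equation (3.2) shows that all solutions exist on $(0,\infty)$.

We use the standard adiabatic iteration
$$W_0=0,\qquad W_{k+1}=i\sigma\Big(1-\partial_yW_k-\frac{\operatorname{Im}W_k}{\sigma y^3}\partial_rW_k\Big).$$
By induction, on $\{\mu\le1\}$ we have $W_{k+1}-W_k=O_k(\sigma\mu^k)$, together with all derivatives in $y\partial_y$ and $\partial_r$. Hence $\xi_k=w-W_k(y,r)$ satisfies
$$\xi_k'=\frac{i\xi_k}\sigma-\frac{i\kappa}{y^3}\operatorname{Im}\xi_k+O_k\big(\mu y^{-3}|\xi_k|+\mu^k\big). \tag{3.3}$$

### 3.1. An obstruction

**Lemma 3.1.** *Let $\varepsilon=0$ and $0<\mu_0\le1/2$. There is $y_*\in(0,1/4]$ such that a solution with $|\zeta(Y)|<1$ for some $Y\ge1/y_*$ has no point $\check y\le y_*$ at which $\mu=\mu_0$ and $|\zeta|\le1$.*

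*Proof.* Suppose there is a sequence of counterexamples with $\check y\to0$ and $Y\to\infty$. Put $\chi=yr'$. If $y\ge\sqrt2$ and $|\zeta|<1$, then $0<\chi<1$, and (3.1) gives $(1-|\zeta|)'\le(1-|\zeta|)/y$. Thus $|\zeta|<1$ on $[\sqrt2,Y]$.

*Logarithmic bounds.* Let $\lambda=\log(1/\check y)$. Since $|w(\check y)|\le\check y^3$, we have $|w|\le y$ for $y\ge\check y$. Hence $(e^r)'\le1/y$. Also $r-(|w|-P)/y^3$ is nondecreasing. Together these give $|r|\le C\lambda$ on $[\check y,1]$.

Put $\omega=1-P/y\ge0$, and let a dot denote $y\,d/dy$. Then
$$\ddot\sigma+3\dot\sigma+2\sigma=\frac{1-\omega}\sigma,\qquad \dot\omega=y^2\chi-\omega,\qquad \dot\sigma+\sigma=\chi\sigma=\frac Q{y^2}.$$
Integrating $(y\omega)'=y^3r'$ by parts gives $y\omega\le2\check y+C\lambda y^3$. So at $\hat y=\check y^{1/3}$ we have $\omega\le C\lambda\hat y^2$ and $(\dot\sigma+\sigma)^2\le2\omega/\hat y^2\le C\lambda$.

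Moreover $\sigma^2\le C\lambda$. Indeed, $\frac12\dot\sigma^2+\sigma^2-\log\sigma$ decreases on each interval where $\dot\sigma>0$. Such an interval starts at $\check y$, or at a point where $\dot\sigma=0$ and $\sigma\le1$.

*Compactness.* The function
$$\mathcal V=\tfrac12(\dot\sigma+\sigma)^2+2\sigma^2-\log\sigma+\frac{\omega^2}{2y^2}-\dot\sigma-3\sigma$$
is coercive in $(\log\sigma,\dot\sigma,\omega/y)$. While $\omega\le1/2$,
$$\dot{\mathcal V}=1+2\sigma-2\sigma^2-2\dot\sigma^2-\frac{2\omega^2}{y^2}-\frac{1-\omega}\sigma\le C-\tfrac12\mathcal V.$$
Hence $\mathcal V\le C+C\lambda(\hat y/y)^{1/2}$. This keeps $\omega\le1/2$ up to a fixed radius. A subsequence therefore converges to a solution with $\mathcal V$ bounded near $0$ and $|\zeta|\le1$ on $[\sqrt2,\infty)$.

*The limit solution.* Near $0$, $\chi$ is bounded, so $\omega=O(y^2)$. The damped equation $\ddot\sigma+3\dot\sigma+2\sigma=1/\sigma$ has only one relatively compact entire orbit, namely $\sigma=2^{-1/2}$. Thus $l=-\log(\sqrt2\sigma)$ and $\psi=\dot l=1-\chi$ tend to $0$ as $y\to0$. They satisfy
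$$\dot\psi=-3\psi+\psi^2+2-2e^{2l}(1-\omega).$$
The equilibrium is linearly stable, so variation of constants gives $\omega\sim y^2/3$ and $\psi\sim2y^2/21$.

While $0<\psi<y^2/6$ and $y\le\sqrt2$, we have
$$0<2l<y^2/6,\qquad 2y^2/9<\omega<y^2/3.$$
It follows that $\dot\psi>0$ if $\psi$ reaches $0$, and $\dot\psi<y^2/3$ if $\psi$ reaches $y^2/6$. Neither barrier can be reached. So $0\le\chi<1$ on all of $(0,\infty)$, which means that $Q\ge0$ and $\sigma$ strictly decreases.

Finally use $\Omega=\int_0^ydy/\sigma$ as the variable. Since $w(0)=0$, at $\Omega=2\pi$ we get $Q=-\int_0^{2\pi}\sigma\sin\Omega\,d\Omega<0$. This is a contradiction. ∎

### 3.2. The outer family

Fix a small $\theta>0$ and an integer $N\ge9/\theta$. Put $Y=\delta^{-\theta}$, and define $y_1$ by $1/(2y_1^2)=\theta L$. For $|\beta|\le\theta L$, consider the solution with $\varepsilon=0$, $r(Y)=\beta$ and $\xi_N(Y)=0$. Let $\Psi(\beta)=\xi_N(y_1)$.

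We claim that
$$|\Psi(\beta)|\le\delta^{1/3},\qquad-3\theta L\le r(y_1)\le-\tfrac12\theta L \tag{3.4}$$
implies
$$\beta\le C,\qquad \Big|r-\beta+\frac1{2y^2}\Big|\le C,\qquad|\zeta|\le C\mu\quad\text{on }[y_1,Y]. \tag{3.5}$$

At $y_1$, (3.4) gives $|\xi_3|\le\sigma\mu^2$. While $\mu\le\mu_0$, $|\zeta|\le1/2$ and $y\le1/4$, the function $\sigma$ increases and $\mu'\ge\mu/(4y^3)$. Then (3.3) gives $|\xi_3|\le C\sigma\mu^2$, and so $|\zeta|\le C\mu$. Fix $\mu_0$ with $C\mu_0<1/2$. By Lemma 3.1 these bounds persist up to $y_*$.

Beyond $y_*$ we have $|w|\le y$. Now (3.2) gives the bound on $r$, and $\mu(y_*)\le\mu_0$ gives $\beta\le C$. On $[y_*,Y]$ we have $\mu\asymp e^\beta y^{-2}$. For $y\ge\max(y_*,Ce^{\beta/2})$, integrating (3.3) backward from $Y$ gives $|\xi_3|\le C\sigma\mu^2$. On the remaining interval, $y$, $\sigma$ and $\mu$ are comparable to $1$. This proves the claim.

For $\beta=-\theta L$, integrate backward from $Y$ while $|\zeta|\le1/2$. Then $-3\theta L<r\le-\theta L$ and $\mu\le\delta^\theta L^3y^{-2}$, so (3.3) gives $|\xi_N|\le\delta^3$. The bootstrap closes, (3.4) holds, and $|\Psi|\le\delta^3$.

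Now increase $\beta$. By (3.5), the first equality in (3.4) is $|\Psi(\beta_+)|=\delta^{1/3}$, at some $\beta_+\le C$. Let $\beta_-$ be the last point before $\beta_+$ where $|\Psi|=\delta^{8/5}$.

By (3.5), the linearization of (3.1) is a rotation plus $O(y^{-1}+y^{-3})$. Its propagators on $[y_1,Y]$ are therefore bounded by $\delta^{-C\theta}$. The first two derivatives of the vector field obey the same bound, so $|\Psi''|\le\delta^{-C\theta}$.

On a subinterval of $[\beta_-,\beta_+]$ of length $\delta^{9/10}$, the function $\Psi$ thus differs from an affine function by $o(|\Psi|)$. Its argument changes there by less than $2\pi$. A continuous branch therefore satisfies
$$|\arg\Psi|\le CL\delta^{-9/10}\quad\text{on }[\beta_-,\beta_+]. \tag{3.6}$$

Let $\tilde r$ solve $\tilde r'=\operatorname{Im}W_N/(\sigma y^3)$, with $\varepsilon=0$ and $\tilde r(Y)=\beta$. For $\varepsilon\in I=[\delta,\delta L^2]$, take the outer solution with $b=\tilde r(\infty)$. It has $\xi_N(\infty)=0$, so (3.3) gives $|\xi_N|\le\delta^3\sigma$ on $[Y,\infty)$.

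Passing from $0$ to $\varepsilon$ changes $a$ and its derivatives by a relative amount $O(\delta^{2-C\theta})$. Gronwall's inequality on $[Y,\infty)$ gives $r(Y)=\beta+O(\delta^{2-C\theta})$. The propagator bound then gives, at $y_1$,
$$\xi^{\rm out}_N=\Psi(\beta)+O(\delta^{2-C\theta})=\Psi(\beta)(1+o(1)),\qquad r^{\rm out}=\beta-\theta L+O(1). \tag{3.7}$$

### 3.3. Matching

Take the central solutions of Lemma 2.4 with $\gamma\in[-2\theta L,\theta L/2]$. On $[y_0,y_1]$, assume $|r-\gamma+1/(2y^2)|\le1$ and $|\xi_N|\le\delta^{1/3}$. Then $\mu\le\delta^{\theta/3}$, and (3.2) gives $r=\gamma-1/(2y^2)+o(1)$.

Since $\kappa\le\min(1,e^{2r}/\varepsilon^2)$, we have $\int_{y_0}^{y_1}\kappa y^{-3}dy\le\log(1/\varepsilon)+C$. So (3.3) gives
$$c\,\varepsilon^{3/2}\le|\xi^{\rm cen}_N|\le C\varepsilon^{1/2},$$
which closes the bootstrap. Also $(\arg\xi_N)'=1/\sigma+O(y^{-3})$ and $0<1/\sigma\le y/\varepsilon$. Hence, at $y_1$,
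$$\frac1{2\varepsilon L^2}-CL^2\le\arg\xi^{\rm cen}_N\le\frac1{4\varepsilon\theta L}+CL^2.$$

On the box of parameters $(\beta,\varepsilon,\gamma)$, define at $y_1$
$$f_1=\log\frac{|\xi_N^{\rm out}|}{|\xi_N^{\rm cen}|},\qquad f_2=\arg\xi_N^{\rm cen}-\arg\xi_N^{\rm out}-2\pi\lfloor\delta^{-1}L^{-5/2}\rfloor,\qquad f_3=r^{\rm cen}-r^{\rm out}.$$
The bounds just proved, with (3.6) and (3.7), give the sign conditions of (PM). At a common zero the two states coincide. ∎

## 4. Proof of Proposition 2.2 in case B

Put $s=\log y$, $f=r-2s$, $m=-1-f-P/y^3$ and $\hbar=\varepsilon e^{-2s}$. With a dot for $d/ds$, system (2.3) becomes
$$\hbar^2(\ddot f+\dot f+2)=e^f-1-f-m,\qquad\dot m=1-e^{-2s}-3(f+m). \tag{4.1}$$

### 4.1. Adiabatic coordinates

For $m>0$, let $F_0(m)$ be the negative root of $e^F-1-F=m$. Put
$$D=1-e^{F_0}\asymp\min(\sqrt m,1),\qquad\lambda=1+e^{-2s},\qquad\mu=\hbar\lambda D^{-3/2}.$$
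Then $F_0'=-1/D$. For $\hbar=0$ we get the *slow flow*
$$\dot m=1-e^{-2s}+3D,\qquad\text{equivalently}\qquad \dot F_0=G_0:=\frac{e^{-2s}-1}D-3.$$
We work in the region where $D\ge c\min(|s|,1)$, $(1-D)e^{-2s}\le C$, and $\mu$ is small. There $\Gamma=(1-D)G_0$ is bounded.

For a function $F(s,m)$, set
$$\mathcal T=\partial_s+(1-e^{-2s}-3F-3m)\partial_m,\qquad G=\mathcal TF,$$
$$\mathcal R(F)=\hbar^2(\mathcal TG+G+2)-(e^F-1-F-m).$$
Define $F_{j+1}=F_j-\mathcal R(F_j)/D$. Each application of $\mathcal T$ costs a factor $\lambda/D$, so each step gains $\mu^2$. For $F=F_k$ we obtain
$$F-F_0=O_k(D\mu^2),\qquad G-G_0=O_k(\lambda\mu^2),\qquad\mathcal R=O_k(D^2\mu^{2k+2}),$$
together with all derivatives in $D\partial_s$ and $D^2\partial_m$.

Put $x_1=f-F$, $x_2=\hbar(\dot f-G)$ and $Z=x_1/D-ix_2/D^{3/2}$. Then $(m,Z)$ determines the state. With $V(x)=\frac12x^2-e^F(e^x-1-x)$,
$$\dot x_1=\frac{x_2}\hbar+3F_mx_1,\qquad\dot x_2=-\frac{V'(x_1)+\mathcal R}\hbar-3x_2+3\hbar G_mx_1. \tag{4.2}$$

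Let $\mathcal E=\frac12x_2^2+V(x_1)-\frac32\hbar x_1x_2/D$ and $A=(2\mathcal E/D^3)^{1/2}$. As $\mu+|Z|\to0$, we have $A=|Z|(1+o(1))$, $\dot D=-\Gamma+o(1)$, and
$$\dot{\mathcal E}=-3x_2^2-\tfrac12\Gamma x_1^2-\frac{3+o(1)}D\mathcal E+O_k\big(\lambda\mu^{2k+1}\sqrt{D\mathcal E}\big).$$
So, when $\mu+|Z|$ is small depending on $k$,
$$|\dot A|\le\frac CD(A+\lambda\mu^{2k}),\qquad\text{and}\qquad\dot A\le\frac{\lambda\mu^{2k}}D\ \text{ where }0\le G_0\le0.9. \tag{4.3}$$
Equations (4.2) also give
$$\frac{d}{ds}\arg Z=\frac{\sqrt D}\hbar\Big(1+O\big(|Z|+\mu+\mu^{2k}/|Z|\big)\Big). \tag{4.4}$$

### 4.2. The corner

The slow flow has a saddle at $(s,F_0)=(0,0)$. Its separatrices have slopes $c_\pm=(-3\pm\sqrt{17})/2$, the roots of $\Pi(v)=v^2+3v-2$.

We will choose a large absolute constant $B$, then $\theta$ small, then $k$ large. Put
$$\nu=\delta^{2/3},\qquad S=\delta^{-\theta},\qquad s_1=\nu S,\qquad I=[\delta,\delta(1+S^{-B})].$$
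For $\beta\in[0,1]$ and $\varepsilon\in I$, consider the solution with
$$Z(s_1)=0,\qquad m(s_1)=\tfrac12c_-^2s_1^2(1+\beta). \tag{4.5}$$

Rescale by $t=s/\nu$, $f\to f/\nu$ and $m\to m/\nu^2$. The system and the constructions of §4.1 extend smoothly to $\nu=0$, $\varepsilon/\delta=1$. The limit is the *model*
$$f''=\tfrac12f^2-m,\qquad m'=2t-3f, \tag{4.6}$$
for which $F_0=-\sqrt{2m}$ and $G_0=2t/F_0-3$. The lines $f=c_\pm t$ are exact solutions.

For $\beta=1$, the slow orbit of the model is, in the variables $(t/S,F_0/S)$, a fixed compact arc in the open sector $F_0<\min(c_+t,c_-t)$. By (4.3), both the model and the true solution follow this arc, and
$$|Z|\le C_kS^{-3k}\quad\text{on }[-S,S]\qquad(\beta=1). \tag{4.7}$$

**Lemma 4.1.** *There are an absolute constant $A_0$ and a number $\beta_0\in(0,1)$ with the following properties. For $\beta\in[\beta_0,1]$, the model solution exists on $[-S,S]$, its linearized propagators are bounded by $S^C$, and*
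$$\tfrac12c_+^2\le m(-S)/S^2\le C.$$
*For $\beta=\beta_0$ we have $|Z(-S)|\ge S^{-A_0}$.*

*Proof.* Let $v=f'$. Then $v''=fv+3f-2t$ and $v'''=fv'+\Pi(v)$. Hence
$$H=\tfrac12v''^2-\tfrac12fv'^2-\Pi(v)v'\qquad\text{satisfies}\qquad H'=-(\tfrac52v+3)v'^2. \tag{4.8}$$

*Step 1: $H$ on the set $Z=0$.* There, for $|t|\le S$ and $F_0\asymp-S$,
$$v=G_0+O_k(S^{-3}),\qquad v'=-\Pi(G_0)/F_0+O_k(S^{-4}),\qquad v''=O_k(S^{-2}),$$
with errors bounded in $C^1$ as functions of $F_0/S$. By induction, each $F_j$ is exact on the lines $F_0=c_\pm t$. So the errors vanish on these lines, which are the simple zeros of $\Pi(G_0)$. Therefore, at $t=\pm S$,
$$H=\frac{\Pi(G_0)^2}{2F_0}\big(1+O_k(S^{-3})\big)\qquad\text{if }Z=0. \tag{4.9}$$
In particular $H(S)<0$ for all $\beta>0$.

*Step 2: concavity.* Call $\beta>0$ *good* if the solution exists on $[-S,S]$, $v'<0$ there, $H(-S)<0$ and $f(-S)<-3$. This is an open condition. Since $\Pi(G_0)<0$ in the open sector, (4.7) and Step 1 show that $\beta=1$ is good.

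For good $\beta$, the inequality $H<0$ at the two endpoints gives $c_-<v<c_+$ and $v''^2\le\Pi(v)^2/|f|$ there. The identity
$$(c_\pm+3)(f-c_\pm t)=v''-f(v-c_\pm)$$
and the inequality $3^{3/2}>\sqrt{17}$ then give $f<c_\pm t$ at the endpoints. By concavity,
$$c_-\le v\le c_+,\qquad f\le\min(c_+t,c_-t)\qquad\text{on }[-S,S]. \tag{4.10}$$
Also $|v'(-S)|\le C/S$, which gives the bounds on $m(-S)$.

Let $(\beta_0,1]$ be the maximal interval of good parameters. These bounds persist at $\beta_0$. Thus $\beta_0>0$, because $\beta=0$ gives $f=c_-t$.

At $\beta_0$ the function $v$ is nonincreasing. By (4.8), $H$ first decreases and then increases. If $H(-S)<0$, then $H<0$ everywhere, so $v'$ never vanishes and $\beta_0$ is good. This contradicts maximality. Hence $H(-S)=0$ at $\beta_0$.

*Step 3: propagators.* Consider $\varphi''=U\varphi-n$, $n'=-3\varphi$, where $|U'|\le4$ and $-CS\le U\le-|t|/2$. With $J=\max(1,-U)$, the positive definite form
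$$E=\varphi'^2+J\varphi^2+2n\varphi+2n^2/J$$
satisfies $|E'|\le CE/J$. So the propagators are bounded by $S^C$. By (4.10) this applies to the linearization of (4.6), where $U=f$.

It also applies to the difference between our solution and $(c_+t,\frac12c_+^2t^2)$, where $U=(f+c_+t)/2$. This difference has size at least $1$ at $t=S$, and so at least $S^{-C}$ at $t=-S$.

Suppose that $|Z(-S)|<S^{-A_0}$ with $A_0$ large. Then $|F_0/S+c_+|\ge S^{-C}$ at $t=-S$. By (4.9), $H(-S)\le-S^{-C}+O(S^{C-A_0})<0$. This is impossible at $\beta_0$. ∎

The true vector field differs from the model by $O(S^C(\nu+S^{-B}))$. Take $B$ large and $\theta\le2/(3B)$. Lemma 4.1 then carries over to the true solutions (4.5), up to negligible errors.

Let $\Psi(\beta,\varepsilon)=Z(-s_1)$ on $[\beta_0,1]\times I$, and identify this rectangle with the unit square. We have
$$|\Psi(\beta_0,\cdot)|\ge\tfrac12S^{-A_0},\qquad|\Psi(1,\cdot)|\le S^{-k},\qquad\|\Psi\|_{C^j}\le C_{j,k}S^{C(j+1)}. \tag{4.11}$$
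The last bound follows by induction on $j$. Each variation solves the linearized equation, with a source made of products of lower variations.

### 4.3. The outer family

For $s\ge s_1$, let $\tilde m$ solve $\dot m=1-e^{-2s}-3(F+m)$ with the initial value in (4.5). Along it $D\asymp\min(s,1)$, and $b=\lim_{s\to\infty}(4s-1-\tilde m)$ exists. Take the outer solution with this $b$.

Along that solution, $x_1$ and $x_2$ are smooth functions of $z=e^{-2s}$ vanishing at $z=0$. Comparing Taylor coefficients in (4.2) gives $Z=O(z^{2k+2})$. For large $k$ we may therefore integrate (4.3) from infinity. This gives $|Z|\le C_k\mu^{2k}$ as long as $m$ is comparable to $\tilde m$.

Moreover $\frac d{ds}(m-\tilde m)=\omega\,(m-\tilde m)-3x_1$, with $\omega\ge-C_k\mu^2/D$. Hence $|m-\tilde m|\le C_kD^2\mu^{2k}$, and the bootstrap closes on $[s_1,\infty)$. By the propagator bound, at $s=-s_1$,
$$Z^{\rm out}=\Psi+O(S^{-k}),\qquad\tfrac12c_+^2-o(1)\le m^{\rm out}/s_1^2\le C_1, \tag{4.12}$$
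with $C_1$ absolute.

### 4.4. The central family

Let $f_*=F_0(m_*)=c_+s+O(s^2)$, $s<0$, be the separatrix of the slow flow
$$(1-e^f)\dot f=e^{-2s}+3e^f-4.$$
Along it, the right side is positive near $s=0$, and has negative derivative at any zero. So it is positive for all $s<0$. Hence $m_*\ge cs^2$, and $f_*=-\frac12e^{-2s}+O(|s|)$ as $s\to-\infty$. Write $D_*=D(m_*)$.

Put $s_0=-\log L$ and $\ell(s)=s_1^{1/2}|s|^{3/2}$. With a small absolute constant $c_1$, consider the tube
$$-c_1\ell\le m-m_*\le C_1\ell,\qquad s_0\le s\le-s_1.$$
It lies in the region of §4.1, and $\mu\le CS^{-3/2}$ in it.

By Lemma 2.4, there is $\gamma_*=O(\log L)$ such that the central solutions with $|\gamma-\gamma_*|\le1$ satisfy
$$m(s_0)=m_*(s_0)-(\gamma-\gamma_*)+o(1),\qquad Z(s_0)=-L^3w(y_0)+O(\delta L^C).$$

In the tube, $|G_0-c_+|<0.1$ for $Cs_1\le|s|\le c$. The rest of the interval contributes at most $C\log L$ to $\int ds/D$, and the whole interval at most $CL$. By (4.3), while the solution stays in the tube,
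$$\delta^M\le|Z|\le\delta^{1/2}L^C. \tag{4.13}$$
Here $M$ is absolute, and we take $k\theta\ge M+1$.

Next,
$$\tfrac d{ds}(m-m_*)=3(D-D_*)+O_k(D|Z|+D\mu^2).$$
The first term has the sign of $m-m_*$. The error is $o(|\dot\ell|)$, and $\dot\ell<0$. So a solution that touches either side of the tube leaves it transversally.

Let $\mathfrak m(\varepsilon,\gamma)$ be the value of $(m-m_*)/\ell$ at the exit time, or at $-s_1$ if there is no exit. For solutions that start outside the tube, use the corresponding endpoint of $[-c_1,C_1]$. Then $\mathfrak m$ is continuous. It equals $C_1$ at $\gamma_*-1$ and $-c_1$ at $\gamma_*+1$.

For solutions that stay in the tube, (4.4) and (4.13) give
$$\arg Z^{\rm cen}(-s_1)=\frac{\Omega}\varepsilon+O(\delta^{-3/4}),\qquad\Omega=\frac{y_0^2}2+\int_{s_0}^{-s_1}e^{2s}\sqrt{D_*}\,ds\ge c. \tag{4.14}$$
The largest error, $O(s_1^{1/2}/\delta)$, comes from replacing $D$ by $D_*$. The number $\Omega$ does not depend on $(\varepsilon,\gamma)$.

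### 4.5. Matching

We control the winding of $\Psi$ by polynomial approximation, in the spirit of Yomdin. Jackson's theorem approximates a $C^j$ function on a square by a polynomial of degree $n$, with error at most $C_jn^{-j}$ times its $C^j$ norm. By (4.11), with $j$ large, there is a polynomial $\mathsf P$ of degree $n\le S^C$ such that $|\mathsf P-\Psi|\le S^{-k}$. The exponent $C$ is absolute.

By Sard's theorem we may assume that $0$ is a regular value of $\mathsf P$. By Bézout's theorem, $\mathsf P$ then has at most $n^2$ zeros. So there is a closed interval $I'\subset I$, of length at least $\delta S^{-C}$, such that $\mathsf P\ne0$ on $[\beta_0,1]\times I'$. Along any segment in this rectangle, $\arg\mathsf P$ changes by at most $\pi n$.

On the box $[\beta_0,1]\times I'\times[\gamma_*-1,\gamma_*+1]$, evaluate everything at $-s_1$ and put
$$f_3=\mathfrak m-(m^{\rm out}-m_*)/\ell.$$
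By (4.12), $f_3$ has opposite signs on the two $\gamma$-faces. Its zeros lie in $\mathcal U=\{-c_1<\mathfrak m<C_1\}$.

On $\mathcal U$, put $\tilde Z=Z^{\rm cen}+\mathsf P-Z^{\rm out}=Z^{\rm cen}(1+o(1))$, and
$$f_1=\log|\mathsf P/\tilde Z|,\qquad f_2=\arg\tilde Z-\arg\mathsf P-2\pi j_0,\quad j_0\in\mathbb Z.$$
For small $\theta$, (4.11) and (4.13) give $f_1>0$ at $\beta=\beta_0$ and $f_1<0$ at $\beta=1$.

Across $I'$, the term $\Omega/\varepsilon$ changes by at least $c\delta^{-1}S^{-C}$. For small $\theta$ this is much larger than $\delta^{-3/4}+n$. By (4.14), a suitable $j_0$ gives $f_2$ opposite signs on the two $\varepsilon$-faces.

So (PM) applies. At a common zero, $m^{\rm cen}=m^{\rm out}$ and $Z^{\rm cen}=Z^{\rm out}$. ∎

## 5. From profiles to blow-up

Let $\mathcal D=\{(\tau,x):\tau\ge0\}\setminus\{(0,0)\}$ and $\varsigma=\tau+|x|^2$. For a profile that is both central and outer, (2.1) defines a solution $X^0=(\rho^0,\phi^0)$ that is smooth on all of $\mathcal D$. The profile $r$ is nonconstant, by the second equation of (2.2) at $y=0$. In case A, $\rho^0$ is bounded above and below.

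Let $\mathcal K$ be the interior of the set of capillarities that have such a profile with $\alpha=0$, $g=0$. By Proposition 2.2, $\mathcal K$ contains $K_0+(\rho/\rho_*)^n$ for large $n$, locally uniformly in $\rho_*$. Taking $\rho_*$ large, and then $n$ large, shows that $\mathcal K$ is dense. The choice $K_0=1/\rho$, $n=2q-2$, $\rho_*=(2q^2)^{-1/n}\to1$ gives $h=\rho^q$.

We use the following result [2, Theorem 1.1]. Smooth data for (1.2) on $\mathbb T^3$ with $\rho>0$ have a unique smooth solution, in both time directions. Its existence time is bounded below in terms of $\min\rho$ and the $H^4$ norm of the data.

### 5.1. Stability

**Lemma 5.1.** *Work on $\mathbb R^3$ or on a torus with periods at least $1$, over a time interval of length at most $3$. Let $X^a$ solve (1.2) with error $E$. Suppose that $\log\rho^a$ and all derivatives of $X^a$ of positive order are bounded. For $k\ge3$, a smooth solution $X$ satisfies*
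$$\sup_t\|X-X^a\|_{H^{2k}}\le C_k\Big(\inf_t\|X-X^a\|_{H^{2k}}+\sup_t\|E\|_{H^{2k}}\Big)$$
*as long as the left side is small. The constants do not depend on the periods. The same estimate holds for the linearized equation.*

*Proof.* We use a weighted energy, as in [11]. Let $(f_1,f_2)=\Delta^k(X-X^a)$ and $D_t=\partial_t+\nabla\phi\cdot\nabla$. Leibniz' rule and $H^2\subset L^\infty$ give
$$D_tf_1=-\rho\Delta f_2-(2k+1)\nabla\rho\cdot\nabla f_2+R_1,$$
$$D_tf_2=K\Delta f_1+(2k+1)\nabla K\cdot\nabla f_1+R_2,$$
with $\|R_j\|_{L^2}\le C(\|X-X^a\|_{H^{2k}}+\|E\|_{H^{2k}})$.

Put $W=(\rho K)^{k+1/2}$ and differentiate $\frac12\int W(f_1^2/\rho+f_2^2/K)$. After integration by parts, the only term that loses a derivative is
$$\int f_1\big(2\nabla W-(2k+1)W\nabla\log(\rho K)\big)\cdot\nabla f_2,$$
and it vanishes. Add $\|X-X^a\|_{L^2}^2$ and apply Gronwall's inequality. ∎

### 5.2. Adding the pressure in case A

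Let $\mathcal H^\lambda$ be the space of pairs of smooth functions on $\mathcal D$, radial in $x$, with $X(c\tau,\sqrt c\,x)=c^\lambda X(\tau,x)$. Let $\mathcal P^\lambda$ consist of the polynomials in $\log\varsigma$ with coefficients in $\mathcal H^\lambda$. Let $\mathcal L$ be the linearization at $X^0$ of (1.2) with $g=0$.

**Lemma 5.2.** *For every integer $j\ge1$, the map $\mathcal L:\mathcal P^j\to\mathcal P^{j-1}$ is onto.*

*Proof.* Fix $E\in\mathcal H^{-1}$. For $X\in\mathcal H^\lambda$, the equation $\mathcal LX=\varsigma^\lambda E$ is a linear system of two second-order ODEs in $y$. Its solutions that are smooth at $y=0$ form a two-dimensional affine family, entire in $\lambda$.

At infinity write $X=|x|^{2\lambda}\check X(z)$. The pair $(\check X,\check X_z)$ solves a system as in Lemma 2.1, with $\mathsf B$ a real multiple of $\begin{pmatrix}0&-\rho\\K&0\end{pmatrix}^{-1}$. This gives a second two-dimensional affine family. Matching the two families is a $4\times4$ linear system, entire in $\lambda$.

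If its determinant vanishes, then $\mathcal LX=0$ for some nonzero $X\in\mathcal H^\lambda$. For very negative real $\lambda$ this is impossible, because Lemma 5.1 on $1\le\tau\le4$ would give
$$\|X(1)\|_{H^6}\le C\|X(4)\|_{H^6}\le C4^\lambda\|X(1)\|_{H^6}.$$
So the solution $X(\lambda)$ is meromorphic in $\lambda$. The residue at $\lambda=j$ of $l!\,(\lambda-j)^{-l-1}X(\lambda)$ lies in $\mathcal P^j$, and $\mathcal L$ maps it to $\varsigma^j(\log\varsigma)^lE$. ∎

Insert a formal sum $X^0+\sum_{j\ge1}X_j$, with $X_j\in\mathcal P^j$, into (1.2) with the given $g$. The terms of degree $j-1$ read $\mathcal LX_j=E_j$, where $E_j\in\mathcal P^{j-1}$ depends only on earlier terms. Lemma 5.2 solves these equations successively.

Borel summation with cutoffs in $\varsigma$ gives a function $X^f$ near the origin of $\mathcal D$. Its error is $O(\varsigma^\infty)$, together with all derivatives.

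### 5.3. Proof of Theorem A

Let $X^1=\chi(x)X^f+(1-\chi(x))(1,0)$, where the cutoff $\chi$ equals $1$ near $0$ and has small support. Regard $X^1$ as a function on $\mathbb T^3$. For small $\tau$, its error $E$ is smooth up to $\tau=0$, and flat at $(0,0)$.

For $x\ne0$, solve recursively for a correction $\sum_{j\ge1}\tau^jY_j(x)$ that cancels the Taylor series of the error at $\tau=0$. Every term of $Y_j$ contains a derivative of $E$, and the other factors grow at most polynomially as $x\to0$. So each $Y_j$ is smooth and flat at $x=0$.

Borel's lemma now gives an approximate solution $X^a$ with these properties:

* its error is $O(\tau^\infty)$ in every $H^s$;
* $c\le\rho^a\le C$;
* $|\partial_\tau^j\partial_x^\beta X^a|\le C_{j,\beta}\,\tau^{-j-|\beta|/2}$ for $j+|\beta|\ge1$.

We remove the error by solving backward from the singular time, following Merle [12]. Let $X_N$ be the exact solution that equals $X^a$ at $\tau=2^{-N}$.

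On each interval $2^{-n}\le\tau\le2^{-n+1}$, rescale time by $2^n$ and space by $2^{n/2}$. This replaces $g$ by $2^{-n}g$, and Lemma 5.1 applies uniformly in $n$. Let $e_n$ be the rescaled $H^{2k}$ norm of $X_N-X^a$ at $\tau=2^{-n}$. For every $M$,
$$e_N=0,\qquad e_{n-1}\le C_ke_n+C_{k,M}2^{-Mn}.$$
Taking $2^M>2C_k$ gives $e_n=O(2^{-Mn})$ for large $n$, uniformly in $N$.

The case $k=3$ and the local theory show that $X_N$ exists on $[2^{-N},\tau_*]$, with $\tau_*>0$ independent of $N$. A subsequence converges to a solution $X$ on $(0,\tau_*]$ with $X-X^a=O(\tau^\infty)$ in every $H^s$. By the local theory, $X$ is smooth on this whole interval.

Take $T=\tau_*$. The bounds on $\rho$ and $\nabla\rho$ follow from those for $X^0$. For $d>3$, extend $X$ as a constant in the extra variables. ∎

### 5.4. Proof of Theorem B

For every large $p$, Proposition 2.2 gives the exact self-similar solution $u^0=\sqrt{\rho^0}\,e^{i\phi^0/2}$, smooth on $\mathcal D$. The error of $\chi u^0$ is smooth and supported away from $x=0$. As in §5.3, a smooth correction gives a compactly supported $u^a$ with error $O(\tau^\infty)$.

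Rescale each dyadic interval as before, and multiply $u$ by $2^{-n/(2p)}$. The equation is unchanged, and $u^a$ is uniformly bounded with all its derivatives. Since the nonlinearity is a polynomial, the analogue of Lemma 5.1 follows from Duhamel's formula in the algebra $H^{2k}$.

The same iteration gives a solution with $u-u^a=O(\tau^\infty)$ in every $H^s$, on $\mathbb R^3$ or on $\mathbb T^3$. Thus $\|u\|_{L^\infty}\asymp\tau^{-1/(2p)}$. Constant extension gives the result on $\mathbb T^d$. ∎
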